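\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\S{\mathcal S}
\def\L{\mathcal L}
\def\sp{\mathop{\mathrm{sp}}\nolimits}
\def\spe{{\rm sp}_{\rm ess}}
\def\sps{{\rm sp}_{\rm sc}}
\def\Op{\mathrm{Op}}
\def\supp{\mathop{\mathrm{supp}}}
\def\<{\langle}
\def\>{\rangle}
\def\e{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the Essential Spectrum of Non-Elliptic\\ Pseudodifferential Operators of Order Less than Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the essential spectrum of Weyl operators whose symbol is real, bounded below and of order less than two. Neither ellipticity nor any regularity of the characteristic set is assumed. The part of the spectrum produced where the Planck function tends to zero is the closure of the union of the spectra of certain second order differential operators with polynomial coefficients. Their symbols are limits of the given symbol under at most $n$ successive non-linear canonical blow-ups of the phase space $\R^{2n}$. The same operators describe the semiclassical spectrum of any non-negative symbol at all scales above $\hbar^{2-\e}$, and they give the best constants in subelliptic estimates. This is an exact counterpart of the eigenvalue estimates of Fefferman and Phong, which hold up to constant factors.
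\end{abstract}

\section{Introduction and main results}\label{intro}

This article concerns Weyl operators $H=a^w$ in $L^2(\R^n)$, with symbols defined on the phase space $\Xi=\R^{2n}$. M\u antoiu \cite{Ma} proved that if the resolvent of $H$ is norm-continuous under phase-space translations, then $\spe(H)$ is the closure of the union of the spectra of the limits of translates of $H$. One of his aims was to reach non-elliptic operators of positive order. For these, translations are in general not enough. The symbol may be small only on a thin curved set, so that its translates diverge almost everywhere although this set carries essential spectrum. We show what should replace translations.

Let $g$ be a H\"ormander metric on $\Xi$, that is, slowly varying, temperate and such that $g\le g^\sigma$. Let $h=\sup(g/g^\sigma)^{1/2}$ be its Planck function. Our only assumption is
\begin{equation}\label{hyp}
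a\in S(h^{-2+\e},g)\ \text{ for some }\e\in(0,1],\qquad a\ \text{is real and bounded below}.
\end{equation}
This covers the H\"ormander classes $S^\mu_{1,0}$ with $\mu<2$ and the Shubin classes $\Gamma^\mu$ with $\mu<4$. The operator $a^w$ is essentially self-adjoint on $\S(\R^n)$ (Lemma \ref{sa}), and $H$ denotes its closure.

A bounded sequence $(u_k)$ is called {\it semiclassical} if $p^wu_k\to0$ for every $p\in S(h,g)$. Let $\sps(H)$ be the set of $\lambda\in\R$ such that $(H-\lambda)u_k\to0$ for some semiclassical sequence of unit vectors. Such sequences tend weakly to zero, so $\sps(H)\subset\spe(H)$. If $h$ vanishes at infinity, all these $p^w$ are compact and $\sps(H)=\spe(H)$.

We now define the localizations. Take points $X=X_k$ with $h(X_k)\to0$. All the objects below depend on $k$. We omit this index, and the relations $\lesssim$, $\asymp$ and the word ``bounded'' are meant uniformly for large $k$.

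\begin{defn}\label{blow}
A {\it blow-up} consists of an integer $m\in\{0,\dots,n\}$ and the following data.
\begin{enumerate}
\item A scale $L_0\asymp h(X)^{-1/2}$ and an affine canonical map $\kappa_0$ with $\kappa_0(0)=X$ and $g_X(\kappa_0(Y)-X)\lesssim|Y|^2/L_0^2$. We set $\eta:=L_0^{-\e/2}$.
\item Scales $L_0\gtrsim L_1\gtrsim\dots\gtrsim L_{m+1}:=\eta^{-11/20}$. We set $\Lambda_i:=\eta L_i^2$, so that $\Lambda_{m+1}=\eta^{-1/10}$.
\item For $1\le i\le m$, canonical maps $\Phi_i$ with $\Phi_i(0)=0$, bounded in $C^\infty$ on a fixed neighborhood of the origin of $\R^{2(n-i+1)}$.
\end{enumerate}
For $t,\tau\in\R^{i-1}$ and $Y\in\R^{2(n-i)}$, these data define canonical maps
\begin{equation}\label{kappa}
\kappa_i(t,t_i;\tau,\tau_i;Y):=\kappa_{i-1}\big(t;\tau;L_i\,\Phi_i(\eta t_i,\tau_i/\Lambda_i,Y/L_i)\big).
\end{equation}
The blow-up is {\it admissible} if the functions
\begin{equation}\label{fi}
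f_i(t,s,y):=\Lambda_{i+1}^{-2}\,(a\circ\kappa_i)(t;\Lambda_{i+1}s;L_{i+1}y),\qquad 0\le i\le m,
\end{equation}
are bounded in $C^\infty$ on a fixed neighborhood of the origin. A finite locally uniform limit $q=\lim a\circ\kappa_m$ along an admissible blow-up is called a {\it limit symbol}. The set of limit symbols is denoted by $\L(a)$.
\end{defn}

Each step thus restricts to a smaller cube, on which $a$ is still of order less than two, applies a smooth canonical map there, and stretches one pair of conjugate variables. The definition is purely classical. Our main result is the following.

\begin{thm}\label{main}
Assume (\ref{hyp}).
\begin{enumerate}
\item Every $q\in\L(a)$ is a polynomial in $(t,\tau)\in\R^{2m}$ of the form
\begin{equation}\label{model}
q(t,\tau)=\sum_{i,l=1}^mA_{il}(t)\tau_i\tau_l+2\sum_{i=1}^mB_i(t)\tau_i+V(t),
\end{equation}
where $A_{il}$ depends only on the $t_p$ with $p<\max(i,l)$, and the degree is bounded in terms of $n$ and $\e$. The differential operator $q^w$ is essentially self-adjoint on $C_c^\infty(\R^m)$. (For $m=0$, $q$ is a constant.)
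\item One has
\begin{equation}\label{formula}
\sps(H)=\overline{\bigcup_{q\in\L(a)}\sp(q^w)}.
\end{equation}
In particular, if $h$ vanishes at infinity, the right-hand side is $\spe(H)$, and $H$ has compact resolvent if and only if $\L(a)$ is empty.
\end{enumerate}
\end{thm}

Formula (\ref{formula}) belongs to the line of results \cite{GI,HM,LS,Ma,RRS}; see also \cite{FH,LiS} for later developments. In those works the limit operators come from translations, combined with gauge transformations in the magnetic case. Non-elliptic operators have been compared with model operators under structural hypotheses. Melin's inequality \cite{Me} uses quadratic models and sees only the scale $\hbar$. The Helffer--Nourrigat theory \cite{HN,No}, completed in \cite{AMY,Mo}, uses representations of nilpotent groups and concerns polynomials in given first order operators. A general non-negative symbol is not a sum of squares of smooth symbols.

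The closest earlier work on general non-negative symbols is that of Fefferman and Phong \cite{FP2,FP3,Fe}. They estimate eigenvalues, up to constant factors, by embedding cubes canonically in the sublevel sets of $a$. Such estimates do not locate the spectrum or its gaps. To our knowledge no exact description was available in this generality.

We borrow from \cite{FP1,FP3} the Calder\'on--Zygmund decomposition of phase space, the normal form at a non-degenerate point and the idea of averaging over the variables already straightened. Lemma \ref{excl} adapts Kohn's commutator argument \cite{Ko}. What makes the outcome exact is an amplification. We prove that an approximate eigenvector at energy $\lambda$ can be carried to a limit operator with an error $C\sqrt\lambda$, where $C$ does not change when $a$ is multiplied by a large constant.

Section \ref{calc} collects the tools. Section \ref{limit} studies the limit operators and proves the inclusion $\supset$ in (\ref{formula}), and Section \ref{proofs} proves the opposite one. The last three sections treat semiclassical spectra, the full essential spectrum in $S^\mu_{1,0}$ and degenerate second order operators. Adding a constant, we assume from now on that $a\ge0$.

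\section{Weyl--H\"ormander calculus}\label{calc}

We use the following facts from \cite[Sect.\,18.4--18.6]{Ho}, for a H\"ormander metric $G$ with Planck function $h_G$.
\begin{itemize}
\item The Weyl product has the expansion $b\#c=bc+\frac1{2i}\{b,c\}+\dots$, each term and remainder gaining one more factor $h_G$. Symbols in $S(1,G)$ give bounded operators. Both facts hold also for symbols with values in operators between Hilbert spaces.
\item Affine canonical maps are implemented exactly by unitary operators.
\item {\it The Fefferman--Phong inequality} \cite{FP1}, \cite[Th.\,18.6.8]{Ho}: if $0\le b\in S(h_G^{-2},G)$, then $b^w\ge-C$.
\end{itemize}
The constants depend only on the structure constants of the metric and the weights and on finitely many seminorms; see \cite{De}. We write $S(1)$ when $G$ is Euclidean.

Let $\Lambda$ be a $G$-continuous temperate weight with $1\le\Lambda\le1/h_G$. For small $r$ there are $G$-balls $B_\nu$ of radius $r$ and centers $Z_\nu$, such that the balls $4B_\nu$ have bounded overlap, and non-negative functions $\chi_\nu,\theta_\nu,\omega_\nu$, bounded in $S(1,G)$ and supported in $B_\nu,2B_\nu,4B_\nu$ respectively, with
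$$
\textstyle\sum_\nu\chi_\nu^2=1,\qquad\theta_\nu=1\ \text{on }B_\nu,\qquad\omega_\nu=1\ \text{on }3B_\nu .
$$
For any set $\mathcal N$ of indices the calculus gives
\begin{equation}\label{mass}
\sum_{\nu\in\mathcal N}\|\chi_\nu^wu\|^2=\Big\<\Big(\sum_{\nu\in\mathcal N}\chi_\nu^2+p_{\mathcal N}\Big)^wu,u\Big\>,\qquad p_{\mathcal N}\ \text{bounded in }S(\Lambda^{-1},G).
\end{equation}

\begin{lem}\label{loc}
Let $0\le b\in S(\Lambda^2,G)$ and $\lambda\ge1$. Let $u\in\S$ be a unit vector with $\|(b^w-\lambda)u\|\lesssim\sqrt\lambda$, and assume that $\sum_{\nu\in\mathcal N}\|\chi_\nu^wu\|^2\ge1/4$. Then there are $\nu\in\mathcal N$ and a unit vector $v\in\S$ such that
$$
\|v-\theta_\nu^wv\|\lesssim\Lambda(Z_\nu)^{-2},\qquad\|((\omega_\nu b)^w-\lambda)v\|\lesssim\sqrt\lambda,
$$
with constants independent of $\lambda$. The assumption on $\mathcal N$ holds for $\mathcal N=\{\nu\mid B_\nu\cap\supp\theta\ne\emptyset\}$ if $\theta$ is bounded in $S(1,G)$ and both $\|u-\theta^wu\|$ and $\sup\Lambda^{-1}$ are small enough.
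\end{lem}

\begin{proof}
Regard $\chi=(\chi_\nu)$ as an $\ell^2$-valued symbol and put $\Lambda_\nu=\Lambda(Z_\nu)$. Modulo $S(1,G)$ one has
$$
{\rm diag}(\omega_\nu b)\#\chi-\chi\#b\equiv-ip,\qquad{\rm diag}(\Lambda_\nu^2\theta_\nu)\#\chi\equiv(\Lambda_\nu^2\chi_\nu),
$$
where $p=(\{b,\chi_\nu\})\in S(\Lambda,G)$. Since $b\ge0$, we have $|b'|_G^2\lesssim\Lambda^2b$, hence $|p|^2\lesssim b$. Since $p$ is real, $p^*\#p-|p|^2\in S(1,G)$. The Fefferman--Phong inequality yields
\begin{equation}\label{sub}
\|p^wu\|^2\lesssim\<b^wu,u\>+C\lesssim\lambda .
\end{equation}
With $u_\nu=\chi_\nu^wu$ we obtain
$$
\sum_\nu\Big(\|((\omega_\nu b)^w-\lambda)u_\nu\|^2+\lambda\Lambda_\nu^4\|u_\nu-\theta_\nu^wu_\nu\|^2\Big)\lesssim\lambda\lesssim\lambda\sum_{\nu\in\mathcal N}\|u_\nu\|^2 .
$$
So the same inequality holds for one non-zero term with $\nu\in\mathcal N$, and we normalize this $u_\nu$. The last assertion follows from (\ref{mass}), because $\sum_{\mathcal N}\chi_\nu^2=1$ on $\supp\theta$.
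\end{proof}

\begin{lem}\label{sa}
The operator $a^w$ is bounded below and essentially self-adjoint on $\S$.
\end{lem}

\begin{proof}
We have $a^w\ge-C_0$ by the Fefferman--Phong inequality. If $T$ is a symmetric Weyl operator, $u\in L^2$ satisfies $Tu=-Cu$, and $S$ has a real symbol in $C_c^\infty$, then
\begin{equation}\label{ims}
-C\|Su\|^2=\<TSu,Su\>+\tfrac12\<[S,[S,T]]u,u\>.
\end{equation}
Take $T=a^w$ and $S=(\sum_{\nu\le N}\chi_\nu^2)^w$. The double commutator is bounded uniformly in $N$, and $S\to1$ strongly. Hence $u=0$ if $C$ is large enough.
\end{proof}

We shall work with coordinates $(t,s,y)\in\R^j\times\R^j\times\R^{2(n-j)}$, and we call $j$ the {\it depth}. For a {\it scale} $\Lambda\ge1$ put $L=(\Lambda/\eta)^{1/2}$ and
$$
\Op(p):=\big[p(t,\tau/\Lambda,Y/L)\big]^w .
$$
The Planck constant is $1/\Lambda$ in the variables $(t,s)$ and $\eta/\Lambda$ in the variables $y$. Writing $y=(\eta t_{j+1},s_{j+1},y')$ passes from depth $j$ to depth $j+1$ at the same scale. This substitution is implemented by a unitary dilation, which we leave implicit.

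\begin{lem}\label{egorov}
Let the canonical maps $\Phi$ of the $y$-space be bounded in $C^\infty$ on a fixed ball around $0$. Then there are global canonical maps $\hat\Phi$, equal to $\Phi$ on a smaller fixed ball and with bounded derivatives, and unitary operators $U$ acting on the last $n-j$ variables and preserving $\S$, such that
$$
\|U^*\Op(p)U-\Op(p\circ\hat\Phi)\|\lesssim(\eta/\Lambda)^2
$$
for $p(t,s,y)$ bounded in $S(1)$. If $p_1(y),p_2(y)$ are bounded in $S(1)$ and the supports of $p_1\circ\hat\Phi$ and $p_2$ are at distance $\gtrsim1$, then $\Op(p_1)U\Op(p_2)=O((\eta/\Lambda)^\infty)$.
\end{lem}

\begin{proof}
Affine maps being quantized exactly, we may assume $\Phi(0)=0$ and $\Phi'(0)=1$. The path $\Phi(ry)/r$, $0\le r\le1$, joins the identity to $\Phi$. Near $0$ it is generated by a time-dependent Hamiltonian $E$, which we cut off to have compact support. Let $\hat\Phi$ and $U$ be the corresponding classical and quantum propagators. With $\hbar=\eta/\Lambda$, the Weyl calculus in $y$ gives $\frac i\hbar[\Op(E),\Op(p)]=\Op(\{E,p\})+O(\hbar^2)$. Duhamel's formula proves the first claim. The second is the usual consequence of Egorov's theorem to all orders \cite[Ch.\,11]{Zw}.
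\end{proof}

We also need an elementary consequence of Taylor's formula and of the equivalence of norms on polynomials of bounded degree.
\begin{itemize}
\item[(I)] Let $p$ be a function on a cube of $\R^j$ such that $\partial_{t_l}^dp=O(M)$ in $C^\infty$ for every $l$, and $|p|\le M$ on a fixed subcube. Then $p=O(M)$ in $C^\infty$ on the whole cube.
\end{itemize}
We fix an integer $d\ge1+8/\e$. Then $\eta^d\Lambda^2\lesssim\eta$ for all scales $\Lambda\lesssim\Lambda_0$, since $\Lambda_0\le\eta^{-4/\e}$.

\section{Limit operators}\label{limit}

Consider an admissible blow-up, and let $f_i^\flat$ be defined like $f_i$ in (\ref{fi}) but at the scale $\Lambda_i$. Then $f_0^\flat$ is bounded near $0$ by (\ref{hyp}), and for $i\ge1$
\begin{equation}\label{flat}
f_i^\flat(t,t_i,s,s_i,y)=f_{i-1}\big(t,s,\Phi_i(\eta t_i,s_i,y)\big).
\end{equation}
Each $t_i$-derivative of (\ref{flat}) produces a factor $\eta$. Also, $\Lambda_{i+1}^2f_i$ is obtained from $\Lambda_i^2f_i^\flat$ by a bounded dilation of $(s,y)$. By induction on $i$ and by (I), there is $c>0$ such that for every $T$
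\begin{equation}\label{poly}
f_i=O(1),\qquad\Lambda_{i+1}^2\,\partial_{t_l}^df_i=O(\eta)\qquad\text{in }C^\infty(|t|\le T,\ |s|+|y|\le c).
\end{equation}
For $i=m$ this gives, on the corresponding set,
\begin{equation}\label{last}
\partial_t^\alpha\partial_\tau^\beta\partial_Y^\gamma(a\circ\kappa_m)=O\big(\Lambda_{m+1}^{2-|\beta|}L_{m+1}^{-|\gamma|}\big).
\end{equation}
The right-hand side is bounded if $|\beta|=2$, and tends to zero if $|\beta|\ge3$ or $\gamma\ne0$.

\begin{proof}[Proof of Theorem \ref{main}, point 1]
By (\ref{poly}) and (\ref{last}), all derivatives of $a\circ\kappa_m$ of high order are locally bounded, so the convergence to $q$ holds in $C^\infty_{\rm loc}$. The limit is independent of $Y$, of degree at most $2$ in $\tau$ and of degree less than $d$ in each $t_l$.

Fix $i$. When the arguments of $\kappa_m$ stay in a compact set, (\ref{kappa}) shows that the last argument $Y$ of $\kappa_i$ satisfies $Y/L_i\to0$. Hence for $l\le i$
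$$
2A_{il}(t)=\lim\,(\partial_{s_i}\partial_{s_l}f_i^\flat)(t_1,\dots,t_i,0,0).
$$
By (\ref{flat}) this does not depend on $t_i,\dots,t_m$.

In particular $\partial_{t_i}\partial_{t_l}A_{il}=0$, and therefore
$$
q^w=\sum D_iA_{il}D_l+\sum(D_iB_i+B_iD_i)+V .
$$
Since $q\ge0$, the matrix $\left(\begin{smallmatrix}A&B\\B^T&V\end{smallmatrix}\right)$ is non-negative, so $q^w\ge0$ on $\S$. Let $u\in L^2$ satisfy $q^wu=-u$. Apply (\ref{ims}) with $S=(\chi(t)\theta(\tau/N))^w$, where $\chi,\theta\in C_c^\infty$ and $\theta=1$ near $0$. As $N\to\infty$ the double commutator stays bounded and converges weakly to $-2A\nabla\chi\cdot\nabla\chi$. Thus
$$
\|\chi u\|^2\le\int(A\nabla\chi\cdot\nabla\chi)\,|u|^2dt .
$$
Take $\chi(t)=\prod_i\chi_0(t_i/r^{w_i})$, with $\chi_0=1$ near $0$ and $1=w_1\ll w_2\ll\dots\ll w_m$. As $A_{ii}$ is a polynomial in $t_1,\dots,t_{i-1}$, we get $A\nabla\chi\cdot\nabla\chi\to0$ uniformly when $r\to\infty$. Hence $u=0$.
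\end{proof}

\begin{prop}\label{easy}
The right-hand side of (\ref{formula}) is contained in $\sps(H)$.
\end{prop}

\begin{proof}
Let $q\in\L(a)$ and $\lambda\in\R$. Let $\varphi\in C_c^\infty(\R^m)$ be a unit vector supported in $|t|\le T$, and put $\beta=\|(q^w-\lambda)\varphi\|$.

At a given depth and at a scale $\Lambda\gtrsim\eta^{-1/10}$, set $\Sigma=\{|t|\le T,\ s=0,\ y=0\}$. Call a sequence of unit vectors $w$ {\it centered} if $w$ is supported in $|t|\le T$ and $w-\Op(\theta)w=O(\eta^\infty)$ for every cut-off $\theta(s)$ or $\theta(y)$ equal to $1$ near $0$. By the calculus, $\Op(p)w=O(\eta^\infty)$ whenever $p=O(\eta^{-N})$ in $S(1)$ and $p$ vanishes on a fixed neighborhood of $\Sigma$. Below, $\omega$ stands for any cut-off equal to $1$ near $\Sigma$ and with small enough support.

We construct, for $i=m,\dots,0$, vectors $w_i$ centered at depth $i$ and scale $\Lambda_{i+1}$ such that
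\begin{equation}\label{up}
\|(\Lambda_{i+1}^2\Op(\omega f_i)-\lambda)w_i\|\to\beta .
\end{equation}
Let $w_m=\varphi\otimes\varphi_0$ with a fixed unit vector $\varphi_0\in\S(\R^{n-m})$, and take $\omega=\omega_0(t)\omega_1(s,y)$. The Weyl symbol of $\Lambda_{m+1}^2\Op(\omega f_m)$ converges to $\omega_0q$ in $C^\infty_{\rm loc}$. By (\ref{last}) and Taylor's formula, its derivatives are uniformly $O(1+|\tau|^2+|Y|^2)$. Since $(\omega_0q)^w\varphi=q^w\varphi$, we get (\ref{up}) for $i=m$.

Assume (\ref{up}) for some $i$. As $\Lambda_{i+1}\lesssim\Lambda_i$, the vector $w_i$ is also centered at the scale $\Lambda_i$. Moreover (\ref{up}) holds with $\Lambda_i$ and $f_i^\flat$, because the two symbols agree near $\Sigma$. If $i\ge1$, then $w_i$ is also centered at depth $i-1$, since $\eta t_i\to0$ on its support. Let $U$ be associated with $\Phi_i$ by Lemma \ref{egorov}, and put $w_{i-1}=Uw_i$. This vector is centered. By (\ref{flat}) it satisfies (\ref{up}) for $i-1$, the Egorov error being $\Lambda_i^2\,O((\eta/\Lambda_i)^2)=O(\eta^2)$.

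Finally let $w$ be the image of $w_0$ under the unitary operator implementing $\kappa_0$. Let $\theta_X,\omega_X$ be cut-offs as in Section \ref{calc} for the $g$-ball of a fixed radius around $X$. In the variable $y=Y/L_0$ they are bounded in $S(1)$ and equal to $1$ near $0$. Hence
$$
w-\theta_X^ww=O(\eta^\infty),\qquad\|((\omega_Xa)^w-\lambda)w\|\to\beta .
$$
Also $((1-\omega_X)a)^w\theta_X^w=O(h(X)^\infty)$. So $u=\theta_X^ww$ satisfies $\|u\|\to1$ and $\|(H-\lambda)u\|\to\beta$.

For $p\in S(h,g)$ we have $\|p^w\theta_X^w\|\le C_ph(X)$, with $C_p$ independent of $q$ and $\varphi$. If $\lambda$ lies in the right-hand side of (\ref{formula}), we can make $\beta$ arbitrarily small. A diagonal choice then gives a semiclassical sequence.
\end{proof}

\section{Proofs}\label{secproofs}\label{proofs}

The remaining inclusion follows from the next statement by letting $R\to\infty$. The restriction $\lambda_0\ge1$ is removed by adding a constant to $a$.

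\begin{prop}\label{key}
There is a constant $C$ such that, for all $\lambda_0\in\sps(H)\cap[1,\infty)$ and all $R\ge1$, some $q\in\L(a)$ satisfies ${\rm dist}(\lambda_0,\sp(q^w))\le C\sqrt{\lambda_0}/R$.
\end{prop}

We work with the symbol $R^2a$ and the energy $\lambda=R^2\lambda_0$. {\it In this section, implicit constants depend only on $n,\e,g$ and the seminorms of $a$, and never on $R$ or $\lambda$.} The estimates hold for $k$ large depending on $R$, and we pass to subsequences freely.

The maps $\kappa$ below are built as in (\ref{kappa}), except that translations of $Y$ and of the newest variable $t_j$ are allowed. These will be removed at the end. A {\it packet} of depth $j$ and scale $\Lambda\lesssim\Lambda_0$ consists of such a map $\kappa$, a domain $D=\{|t|_\infty<4,\ |s|<c_1,\ |y|<c_2\}$ with $c_1,c_2\asymp1$, and a unit vector $u\in\S$, with the following properties.
\begin{itemize}
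\item[(P1)] The function $f(t,s,y)=\Lambda^{-2}R^2(a\circ\kappa)(t;\Lambda s;Ly)\ge0$ is bounded in $C^\infty(D)$, and $\Lambda^2\partial_{t_i}^df=O(\eta)$ in $C^\infty(D)$ for $i\le j$.
\item[(P2)] For each $i\le j$ there is a smooth function $e_i\gtrsim1$ such that
$$
\int_{[0,1]^{i-1}}(\partial_{s_i}f)(t;0,\dots,0,s_i,\dots,s_j;y)\,dt_1\cdots dt_{i-1}=e_is_i .
$$
\item[(P3)] There is $\theta$ bounded in $S(1)$, whose support $K\subset D$ is at distance $\gtrsim1$ from $\partial D$, such that
$$
\|u-\Op(\theta)u\|\lesssim\Lambda^{-2},\qquad\|(\Lambda^2\Op(\omega f)-\lambda)u\|\lesssim\sqrt\lambda .
$$
Here $\omega\ge0$ is a cut-off in $D$, equal to $1$ on a fixed neighborhood of $K$.
\end{itemize}
The first estimate in (P3) shows that $\omega f$ may be changed by any bounded symbol vanishing on a fixed neighborhood of $K$, at a cost $O(1)$. In particular the choice of $\omega$ is irrelevant.

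Lemma \ref{loc} will be applied at most $2n+5$ times. Each application enlarges the $t$-projection of $K$ by $O(r)$, so for small radii it stays in $|t|_\infty\le1$. We write
$$
\bar f(y):=\int_{[0,1]^j}f(t,0,y)\,dt .
$$

\begin{lem}\label{root}
There is a packet of depth $0$ and scale $\Lambda_0$.
\end{lem}

\begin{proof}
Let $u_k\in\S$ be a semiclassical sequence of unit vectors with $(H-\lambda_0)u_k\to0$. We use the partition of Section \ref{calc} for $G=g$, with the weight $1/h$. Let $\vartheta$ be the sum of the $\chi_\nu^2$ for which $R^2h(Z_\nu)^\e\ge1$. Then $b=R^2(1-\vartheta)a$ is bounded in $S(h^{-2},g)$ uniformly in $R$. Since $\vartheta a\in S(h,g)$, we have $(b^w-\lambda)u_k\to0$.

By (\ref{mass}), $\sum_\nu\|\chi_\nu^wu_k\|^2\to1$, while for each $h'>0$ the terms with $h(Z_\nu)>h'$ contribute $o(1)$. So Lemma \ref{loc} provides a vector localized in a $g$-ball around a point $X$ with $h(X)\to0$. On this ball $b=R^2a$.

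Put $L_0=h(X)^{-1/2}$. By \cite[Lemma 18.6.4]{Ho} there is $\kappa_0$ as in Definition \ref{blow}. In the variable $y=Y/L_0$, the symbol $R^2a$ is $O(R^2\eta^2\Lambda_0^2)$ in $C^\infty$ on that ball, and $R\eta\le1$ for large $k$. Apply Lemma \ref{loc} again, with the metric $|dy|^2$, the weight $\Lambda_0$ and a smaller radius, and translate $y$ to the center of the selected ball.
\end{proof}

The next step passes to the natural scale of the symbol. A {\it zoom} replaces $(s,y)$ by $(\rho^2s,y_0+\rho y)$ with $\rho\lesssim1$. It replaces $\Lambda$ by $\rho^2\Lambda$ and $f$ by $\rho^{-4}f(t,\rho^2s,y_0+\rho y)$.

\begin{lem}\label{zoom}
Consider a packet with $\Lambda\ge\eta^{-1/10}$. Let $\Lambda_*$ be either $\eta^{-1/10}$ or a large enough constant, and let $\delta>0$ be small. Then a zoom produces a packet of scale at least $\Lambda_*$, of one of the following types:
\begin{itemize}
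\item[(A)] the scale equals $\Lambda_*$;
\item[(B)] $|s|+\bar f(y)\ge\delta/2$ on $K$;
\item[(C)] $\bar f(0)\le\delta$, the Hessian $\bar f''(0)$ has an eigenvalue $\ge\delta_0$, and $K\subset\{|s|+|y|\le2\delta\}$.
\end{itemize}
The constant $\delta_0>0$ and the constants in (P1) and (P2) do not depend on $\delta$. No constant depends on $\Lambda_*$.
\end{lem}

\begin{proof}
Write $z=(s,y)$ and $|z|_*=|s|^{1/2}+|y|$. To a multi-index $\gamma=(\gamma_s,\gamma_y)$ give the weight $w(\gamma)=2|\gamma_s|+|\gamma_y|$. Let $F=\omega_1(z)f$, where the cut-off $\omega_1$ equals $1$ except in a thin layer along the boundary of the $z$-domain. Define
$$
\rho(z)=\max\Big\{(\Lambda_*/\Lambda)^{1/2},\ \min(|s|,1)^{1/2},\ \max_{w(\gamma)<4}\ \sup_{|t|_\infty<4}|\partial_z^\gamma F(t,z)|^{1/(4-w(\gamma))}\Big\}.
$$
Then $\rho\lesssim1$. The derivatives of weight at least $4$ are bounded, so Taylor's formula gives
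\begin{equation}\label{lip}
\rho(z')\lesssim\rho(z)+|z-z'|_* .
\end{equation}

Put $\Lambda'=\rho^2\Lambda\ge\Lambda_*$ and
$$
G=dt^2+\rho^{-4}ds^2+\rho^{-2}dy^2=dt^2+\Lambda'^{-2}d\tau^2+\eta\Lambda'^{-1}dY^2 .
$$
By (\ref{lip}), $G$ is slowly varying. We have $G^\sigma=\Lambda'^2dt^2+d\tau^2+\eta^{-1}\Lambda'dY^2$, so $h_G\le1/\Lambda'$. Also (\ref{lip}) reads
$$
\Lambda'(z')\lesssim\Lambda'(z)+|\tau-\tau'|+\eta|Y-Y'|^2 .
$$
The last two terms are bounded by $1+G^\sigma(z-z')$, with $G^\sigma$ taken at any point. Thus $G$ and $\Lambda'$ are temperate, with uniform constants. Moreover
\begin{equation}\label{symb}
|\partial_t^\alpha\partial_z^\gamma F|\lesssim\rho^{4-w(\gamma)}.
\end{equation}
This is clear if $w(\gamma)\ge4$. Otherwise it follows from the definition of $\rho$, from (P1) and from (I), because $\Lambda^{-2}\le\rho^4$.

So $b=\Lambda^2\omega_0(t)F$ is bounded in $S(\Lambda'^2,G)$, where $\omega_0$ is a cut-off in $t$. Lemma \ref{loc}, with a radius $r\ll\delta$, selects a ball that meets $K$. Let $(t_0,s_0,y_0)$ be its center. Zoom at $y_0$ with $\rho=\rho(s_0,y_0)$, and put $\tilde s=s_0/\rho^2=O(1)$. The new domain is $\{|t|_\infty<4,\ |s|<|\tilde s|+c,\ |y|<c\}$, with $c$ so small that $\omega_1=1$ on it. Property (P1) follows from (\ref{lip}) and (\ref{symb}). Property (P2) is invariant under zooms. Property (P3) is the conclusion of Lemma \ref{loc}, with $K$ inside the ball of radius $2r$ around $(t_0,\tilde s,0)$. From now on $f$ denotes the new function.

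Suppose that (A) fails. We claim that
\begin{equation}\label{nondeg}
|\tilde s|+\bar f(0)+|\bar f''(0)|\ge3\delta_0
\end{equation}
for some $\delta_0>0$ and all small $\eta$. The possible functions $f$ form a bounded set in $C^\infty$, independently of $R$ and $\delta$. If (\ref{nondeg}) were false, we would obtain a limit $f\ge0$, polynomial in $t$, with $\tilde s=0$, $\bar f(0)=0$ and $\bar f''(0)=0$.

For $t\in[0,1]^j$, positivity then forces the following derivatives to vanish at $z=0$, in this order: $f$ and $\partial_zf$, then $\partial_y^2f$, then $\partial_s\partial_yf$ and $\partial_y^3f$. These are all the derivatives of weight less than $4$. Being polynomials in $t$, they vanish for every $t$. But by the choice of $\rho$, either $|\tilde s|\ge1$ or one of these derivatives has supremum $1$ at $z=(\tilde s,0)$. This contradiction proves (\ref{nondeg}).

If $|\tilde s|+\bar f(0)\ge\delta$, we are in case (B). Otherwise $|\bar f''(0)|\ge2\delta_0$. Since $\bar f\ge0$ and $\bar f(0)\le\delta$, the eigenvalues of $\bar f''(0)$ are at least $-C\sqrt\delta$. This gives (C).
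\end{proof}

\begin{lem}\label{excl}
For fixed $R$, a sequence of packets of type (B) cannot have $\Lambda\to\infty$.
\end{lem}

\begin{proof}
Suppose that $\Lambda\to\infty$. Along a subsequence, the functions $f$ converge in $C^\infty$ to a function $f_\infty\ge0$, which is polynomial in $t$ and satisfies (P2). Along a further subsequence, $\|\Op(p)u\|^2\to\int p^2d\mu$ for all real test functions $p$, where $\mu$ is a semiclassical measure \cite[Ch.\,5]{Zw}. By (P3), $\mu$ is a probability measure with compact support in the limit domain, and $|s|+\bar f_\infty(y)>0$ on $\supp\mu$.

Let $\mathcal I$ be the ideal of smooth functions vanishing on $\supp\mu$. Let $\mathcal D$ be the set of vector fields mapping $\mathcal I$ into itself. It is a Lie algebra and a module over the smooth functions, and it contains $p\,\mathsf v$ for every $p\in\mathcal I$ and every vector field $\mathsf v$. By (P3), $f_\infty\in\mathcal I$. As $f_\infty\ge0$, its first derivatives are in $\mathcal I$ too. Write $\mathsf H_p=\partial_sp\cdot\partial_t-\partial_tp\cdot\partial_s$ and $b_i=\partial_{s_i}f_\infty$.

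We first show that $\mathsf H_{b_i}\in\mathcal D$. Since $|\partial_{s_i}(\omega f)|^2\lesssim\omega f$, the argument for (\ref{sub}) shows that $Tu$ is bounded, where $T=\Lambda\Op(\partial_{s_i}(\omega f))$. Let $p\in\mathcal I$ be real and supported where $\omega=1$, which is no restriction. Put $P=\Op(p)$ and $W=\Op(\mathsf H_{b_i}p)$. The Poisson bracket in $y$ carries a factor $\eta$, so $i[T,P]=W+o(1)$ in norm. Hence
$$
\|Wu\|^2\le|\<Pu,TWu\>|+|\<Tu,PWu\>|+o(1).
$$
Here $Pu\to0$, the vector $TWu=WTu+[T,W]u$ is bounded, and $PWu=WPu+o(1)$. So $Wu\to0$, that is, $\mathsf H_{b_i}p\in\mathcal I$.

Next we prove by induction on $i$ that $s_i\in\mathcal I$ and $\partial_{t_i}\in\mathcal D$. Assume this for the indices $l<i$. For every derivative $\partial^\alpha$ in $t_1,\dots,t_{i-1}$ we then have $\partial^\alpha b_i\in\mathcal I$ and, by taking Lie brackets, $\mathsf H_{\partial^\alpha b_i}\in\mathcal D$. Let $\beta$ be the average of $b_i$ over $(t_1,\dots,t_{i-1})\in[0,1]^{i-1}$. Taylor's formula for polynomials writes $\beta$ as a finite sum $\sum c_\alpha(t)\partial^\alpha b_i$. Hence $\beta\in\mathcal I$ and $\mathsf H_\beta\in\mathcal D$. By (P2),
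$$
\beta=e_is_i+\sum_{l<i}s_lv_l
$$
with smooth functions $v_l$. For $l<i$ we have $s_lv_l\in\mathcal I$ and $\mathsf H_{s_lv_l}=v_l\partial_{t_l}+s_l\mathsf H_{v_l}\in\mathcal D$. As $e_i>0$, it follows that $s_i\in\mathcal I$. Then $e_i\partial_{t_i}=\mathsf H_{e_is_i}-s_i\mathsf H_{e_i}\in\mathcal D$, which completes the induction.

Consequently all the $t$-derivatives of $f_\infty$ are in $\mathcal I$, and so is its average in $t$. Thus $s=0$ and $\bar f_\infty(y)=0$ on $\supp\mu$, a contradiction.
\end{proof}

\begin{lem}\label{straight}
If $\delta$ is small enough, a packet of type (C) and depth $j$, with $\Lambda\ge\eta^{-1/10}$, produces a packet of depth $j+1$ and the same scale, by a map of the form (\ref{kappa}).
\end{lem}

\begin{proof}
After an orthogonal and symplectic change of variables we have $y=(x,\xi,y')$ with $\partial_\xi^2\bar f(0)\ge\delta_0$. Positivity gives $|\bar f'(0)|\lesssim\sqrt\delta$. So, on a neighborhood of $0$ independent of $\delta$, the equation $\partial_\xi\bar f=0$ defines a graph $\xi=\phi(x,y')$, with $\phi$ bounded in $C^\infty$ and $\phi(0)=O(\sqrt\delta)$.

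Let $\Psi_x$ be the flow, in the variables $y'$, of the Hamiltonian $-\phi(x,\cdot)$ depending on the time $x$. The map
$$
\Phi(x,\xi,y')=\big(x,\ \xi+\phi(x,\Psi_x(y')),\ \Psi_x(y')\big)
$$
is canonical and bounded in $C^\infty$ near $0$, and
\begin{equation}\label{normal}
\partial_\xi(\bar f\circ\Phi)=e\,\xi,\qquad e\ge\delta_0/2 .
\end{equation}
We fix $\delta$ so small that the $y$-projection of $K$ lies well inside the image of the ball on which Lemma \ref{egorov} gives $\hat\Phi=\Phi$. Then $U^*u$ satisfies the two estimates in (P3) with $\theta\circ\hat\Phi$ and $(\omega f)\circ\hat\Phi$. The Egorov error in the second one is $O(\eta^2)$.

Now write $x=\eta t_{j+1}$ and $\xi=s_{j+1}$. Apply Lemma \ref{loc} with the Euclidean metric in the coordinates of depth $j+1$, and translate $t_{j+1}$ to the center of the selected ball. This gives (P3). Property (P1) holds because $\eta^d\Lambda^2\lesssim\eta$. Property (P2) is inherited for $i\le j$, and for $i=j+1$ it is (\ref{normal}).
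\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
{\it Step 1: the blow-up.} Start from Lemma \ref{root} and apply Lemma \ref{zoom} with $\Lambda_*=\eta^{-1/10}$. Type (B) is excluded by Lemma \ref{excl}. In case (C), apply Lemma \ref{straight} and zoom again. Case (C) cannot occur at depth $n$. So we reach a packet of type (A), of some depth $m\le n$ and of scale $\Lambda=\eta^{-1/10}$.

{\it Step 2: freezing $y$.} Apply Lemma \ref{loc} to this packet with the metric $G=dt^2+ds^2+\eta^{-1/2}dy^2$. Let $y_1$ be the $y$-coordinate of the selected center. We have $\omega_\nu(f-f(\cdot,\cdot,y_1))=O(\eta^{1/4})$ in $S(1,G)$, and $\Lambda^2\eta^{1/4}\to0$. Hence the new vector satisfies (P3) for $f(t,s,y_1)$, with cut-offs depending only on $(t,s)$. The operators involved act only on the variables $t$. Expand the vector in an orthonormal basis of $L^2(\R^{n-m})$ and select a component, as in Lemma \ref{loc}. We obtain a packet in $L^2(\R^m)$, without variables $y$.

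Each of the successive domains lies, with a fixed margin, inside the previous one. We may therefore re-center all the maps, from the last to the first, at the images of the point $(0,0,y_1)$. This absorbs the translations into $\kappa_0$ and the $\Phi_i$, and changes $g_X$ and $h(X)$ by bounded factors. The result is a blow-up in the sense of Definition \ref{blow}. It is admissible by (P1) for the zoomed packets.

{\it Step 3: the limit symbol.} Apply Lemma \ref{zoom} to the packet without variables $y$, now with $\Lambda_*$ a large constant. Type (C) is impossible. By Lemma \ref{excl}, the new scale, denoted again by $\Lambda$, is bounded along a subsequence. (This bound may depend on $R$.) By (P1), $a\circ\kappa_m$ is then bounded in $C^\infty$ near $(t,\tau)=0$ on $Y=0$. Together with (\ref{poly}), (\ref{last}) and (I), this shows that it is locally bounded in $C^\infty$. So a subsequence converges to some $q\in\L(a)$.

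{\it Step 4: the approximate eigenvector.} Put $p(t,s)=\Lambda^{-2}R^2q(t,\Lambda s)$. Then $\Lambda^2(f-p)\to0$ in $C^\infty(D)$. So for large $k$, (P3) holds with $p$ in place of $f$. The polynomial $p$ has bounded degree, and by (P1) its coefficients are $O(1)$, uniformly in $R$.

Let $v=\Op(\theta)u\in\S(\R^m)$. If $\Lambda_*$ is large enough, then $\|v\|\ge1/2$. Property (P3) implies $\lambda\lesssim\Lambda^2$, so replacing $u$ by $v$ costs $O(1)$. Also $\Lambda^2\Op((1-\omega)p)\Op(\theta)=O(1)$, because the supports are disjoint and $p$ has polynomial growth. Since $\Lambda^2\Op(p)=R^2q^w$, we obtain
$$
\|(R^2q^w-R^2\lambda_0)v\|\le CR\sqrt{\lambda_0}\,\|v\|,
$$
with $C$ independent of $R$. Dividing by $R^2$ proves the proposition. (If $m=0$, Step 2 already gives this inequality for the constant $q$.)
\end{proof}

Propositions \ref{easy} and \ref{key} together prove (\ref{formula}), and the proof of Theorem \ref{main} is complete.

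\section{Some comments and extensions}\label{comments}

The proofs never use that the symbol is the same for all $k$. This gives a semiclassical version.

Let $b_\hbar\ge0$ be bounded in $S(1)$, and let $\mu_\hbar\ge\hbar^{2-\e}$. The symbols $a_\hbar(X)=\mu_\hbar^{-1}b_\hbar(\sqrt\hbar X)$ are bounded in $S(\hbar^{-2+\e},\hbar|dX|^2)$. Define the set $\L$ of their limit symbols by Definition \ref{blow}, along sequences $\hbar_k\to0$.

\begin{thm}\label{semi}
The set of limit points, as $\hbar\to0$, of $\mu_\hbar^{-1}\sp\big(b_\hbar^w(x,\hbar D)\big)$ is the closure of $\bigcup_{q\in\L}\sp(q^w)$. In particular
$$
\liminf_{\hbar\to0}\ \mu_\hbar^{-1}\inf\sp\big(b_\hbar^w(x,\hbar D)\big)=\inf_{q\in\L}\ \inf\sp(q^w).
$$
\end{thm}

\begin{proof}
The operator $\mu_\hbar^{-1}b_\hbar^w(x,\hbar D)$ is unitarily equivalent to $a_\hbar^w$. Sections \ref{limit} and \ref{proofs} apply with $h=\hbar_k$. Only Lemma \ref{root} changes: since $h$ is constant and tends to zero, one takes $\vartheta=0$ and lets $\mathcal N$ be the set of all indices. The last formula follows because the operators $a_\hbar^w$ are uniformly bounded below.
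\end{proof}

\begin{rem}
For $m=1$ the coefficient $A_{11}$ is constant. So $q^w$ is either a multiplication operator or is gauge equivalent to a Schr\"odinger operator with a polynomial potential.

Every non-negative polynomial potential $V$ occurs. Take $n\ge2$ and the Shubin metric $g=|dX|^2/\<X\>^2$, and put
$$
a=\<X\>^{2\alpha}\xi_1^2+V(\<X\>^{-\alpha}x_1).
$$
If $\alpha<1$ is close to $1$, then (\ref{hyp}) holds for small $\e$. Let $X\to\infty$ with $x_1=\xi_1=0$. The translates of $a$ diverge off the hyperplane $\xi_1=0$. However, the blow-up with $L_0=\<X\>$, $\Phi_1={\rm id}$ and $\eta L_1=\<X\>^\alpha$ is admissible for small $\e$, and it gives $q=\tau^2+V(t)$. Hence $\sp(D^2+V)\subset\spe(H)$.
\end{rem}

\begin{rem}
We do not treat the endpoint $\e=0$, since the small parameter $\eta$ is what makes the limits polynomial. We also do not treat symbols unbounded below. For band-dominated operators the closure in the limit operator formula is superfluous \cite{LiS}; we do not know whether this is so in (\ref{formula}).
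\end{rem}

\section{Symbols of type $(1,0)$}\label{kn}

For $S^\mu_{1,0}$ one has $h=\<\xi\>^{-1}$, which does not vanish when only $x$ diverges. The missing part of the essential spectrum is then given by translations. Let $\mathcal T(a)$ be the set of locally uniform limits of $a(x+x_k,\xi)$ with $x_k\to\infty$.

\begin{thm}\label{full}
If $a\in S^\mu_{1,0}$, with $0\le\mu<2$, is real and bounded below, then
$$
\spe(H)=\overline{\bigcup_{q\in\mathcal T(a)\cup\L(a)}\sp(q^w)} .
$$
\end{thm}

\begin{proof}
Translates of Schwartz functions show that $\sp(q^w)\subset\spe(H)$ for $q\in\mathcal T(a)$. With Theorem \ref{main}, this gives one inclusion.

Let $\theta\in C_c^\infty$ satisfy $0\le\theta\le1$ and $\theta=1$ near $0$. Put $\theta_N=\theta(D/N)$ and $\varkappa=1-\mu/2$. A bounded sequence is semiclassical if and only if $\theta_Nu_k\to0$ for every $N$. The symbols $p=N^\varkappa\{a,\theta(\xi/N)\}$ are bounded in $S^{\mu/2}_{1,0}$ and satisfy $p^2\lesssim a$. As in (\ref{sub}),
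\begin{equation}\label{comm}
\|[H,\theta_N]u\|^2\lesssim N^{-2\varkappa}\big(\<Hu,u\>+C\|u\|^2\big).
\end{equation}

Let $u_k$ be a Weyl sequence for $\lambda\in\spe(H)\setminus\sps(H)$. It is not semiclassical. So, along a subsequence, $v_k=\theta_Nu_k$ has norm at least $c>0$ for all large $N$. By (\ref{comm}), $\|(H-\lambda)v_k\|\lesssim N^{-\varkappa}$ for large $k$. Also $v_k\to0$ in $L^2_{\rm loc}$.

Take a partition $\sum_{\nu\in\mathbb Z^n}\chi_\nu^2=1$ with $\chi_\nu(x)=\chi(x/N^2-\nu)$. Then
$$
\sum_\nu\|[H,\chi_\nu]v_k\|^2\lesssim N^{-4}\|v_k\|_{H^1}^2\lesssim N^{-2},\qquad\sum_\nu\|\chi_\nu v_k\|_{H^3}^2\lesssim N^6 .
$$
We can therefore select $\nu_k\to\infty$ such that the normalized vectors $w_k=\chi_{\nu_k}v_k/\|\chi_{\nu_k}v_k\|$ satisfy $\|w_k\|_{H^3}\lesssim N^3$ and $\|(H-\lambda)w_k\|\lesssim N^{-\varkappa}$. After translation, a subsequence converges in $H^2$, and the translated symbols converge to some $q\in\mathcal T(a)$. Thus ${\rm dist}(\lambda,\sp(q^w))\lesssim N^{-\varkappa}$, and $N$ is arbitrary.
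\end{proof}

\section{Second order differential operators}\label{second}

Consider the operator $\sum_{j,l}D_ja_{jl}(x)D_l$, where the real matrix $(a_{jl})$ is non-negative and has bounded derivatives of all orders. It may degenerate in any way. Up to a bounded term it equals $a^w$, with $a=\sum a_{jl}\xi_j\xi_l$. Fefferman and Phong \cite{FP4} characterized the exponents $\gamma$ for which such an operator satisfies a subelliptic estimate. Theorem \ref{main} gives the best constant, for any non-negative second order symbol.

\begin{cor}
Let $0\le a\in S^2_{1,0}$ and $0<\gamma\le1$. Let $c_\gamma$ be the supremum of the numbers $c$ for which there is $C$ such that
\begin{equation}\label{subell}
\<a^wu,u\>\ge c\|u\|_{H^\gamma}^2-C\|u\|^2,\qquad u\in\S .
\end{equation}
Then, with the convention $\inf\emptyset=+\infty$,
$$
c_\gamma=\inf\big\{\inf\sp(q^w)\ \big|\ q\in\L(\<\xi\>^{-2\gamma}a)\big\}.
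$$
\end{cor}

\begin{proof}
Let $B=(\<\xi\>^{-2\gamma}a)^w$, which has order less than two. The difference $\<D\>^{-\gamma}a^w\<D\>^{-\gamma}-B$ has order $-2\gamma$. So (\ref{subell}) holds for some $C$ if and only if $B\ge c-C\<D\>^{-2\gamma}$ for some $C$. By Theorem \ref{main} it suffices to show that $c_\gamma=\inf\sps(B)$.

If $B\ge c-C\<D\>^{-2\gamma}$, then testing on semiclassical sequences gives $\sps(B)\subset[c,\infty)$.

If this inequality fails for every $C$, there are unit vectors with $\<Bu_k,u_k\>\le c$ and $\<D\>^{-\gamma}u_k\to0$. They form a semiclassical sequence. Their spectral measures are tight, and a weak limit has a point $\lambda\le c$ in its support. Let $\varphi\in C_c(\R)$ with $\varphi(\lambda)\ne0$. Along a subsequence, $\|\varphi(B)u_k\|$ is bounded away from zero.

By (\ref{comm}), $[(B\pm i)^{-1},\theta_N]\to0$ in norm. Hence $[\varphi(B),\theta_N]\to0$ in norm, and the sequence $\varphi(B)u_k$ is semiclassical. Shrinking the support of $\varphi$ and taking a diagonal sequence, we get $\lambda\in\sps(B)$.
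\end{proof}

\end{document}
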